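# The twisted Gan–Gross–Prasad conjectures for GL(V)/U(V): generic and non-tempered representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over $\mathbb R$, and over $p$-adic fields with $p$ odd, we prove the local twisted Gan–Gross–Prasad conjecture for $\mathrm U(V)\subset \mathrm{GL}(V)$ in full. We also classify the irreducible unitary representations of $\mathrm{GL}(V)$ that admit a nonzero $\mathrm U(V)$-map to the Weil representation. This proves the non-tempered twisted conjecture over these $p$-adic fields and determines the exact correction it needs over $\mathbb R$.

## 1. Introduction

Let $E/F$ be a quadratic extension of local fields of characteristic zero, with conjugation $\sigma$. Fix a nontrivial additive character $\psi$ of $F$, and a character $\mu$ of $E^\times$ restricting to $\omega_{E/F}$ on $F^\times$. For a skew-Hermitian space $V$ of dimension $n$, let $\omega_V=\omega_{V,\psi,\mu}$ be the smooth Weil representation of $\mathrm U(V)$.

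For a smooth representation $\pi$ of $\mathrm{GL}_n(E)$ of finite length (Casselman–Wallach if $E=\mathbb C$), put
$$m_V(\pi)=\dim\operatorname{Hom}_{\mathrm U(V)}(\pi,\omega_V),\qquad m(\pi)=\sum_V m_V(\pi).$$
The sum is over isometry classes. Gan, Gross and Prasad made two conjectures.

**Conjecture 1** ([GGP, Conjecture 2.1]). *Every irreducible $\pi$ has $m_V(\pi)\le1$. If $\pi$ is generic, then $m(\pi)=1$, and the space with $m_V(\pi)=1$ satisfies*
$$\mu(\det V)=\epsilon(\tfrac12,\pi\times{}^\sigma\pi^\vee\times\mu^{-1},\psi_E)\,\omega_\pi(-1)^n\,\omega_{E/F}(-1)^{n(n-1)/2}.\tag{1}$$

**Conjecture 2** ([GGP, §7]). *Let $\pi$ be of Arthur type. Then $m(\pi)=1$ if its A-parameter is the sum of a tempered parameter and of terms*
$$N\boxtimes\mathrm{Sym}^{d}\ \oplus\ \mu N^\sigma\boxtimes\mathrm{Sym}^{d-1}\qquad(N\text{ tempered},\ d\ge1).\tag{2}$$
*Otherwise $m(\pi)=0$.*

### Previous results

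The paper [GGP] verifies the generic statement for $n\le2$, for unitary principal series and for the Steinberg representation. It also reduces the tempered case to discrete series and treats some non-tempered examples.

The best general result is due to Le [Le1, Theorem 1.2]: for $p$-adic $F$ and *tempered* $\pi$, one has $m(\pi)=1$ and (1). According to [Le2], that proof assumes $p$ odd. The papers [CG] and [Le2] concern the companion problem $\mathrm U(V)\subset\mathrm U(V_K)$. To my knowledge, neither conjecture above was known for general $n$ over any local field.

### New results

Let $\nu=|\det|_E$. Let $\mathcal D$ be the set of irreducible essentially square-integrable representations of all the groups $\mathrm{GL}_r(E)$. For $E=\mathbb C$ these are the characters of $\mathbb C^\times$.

For irreducible $\pi$, let $e(\pi)\in\mathbb R$ be the number such that $\pi\nu^{-e(\pi)}$ has unitary central character. Put
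$$T\pi=(\mu\circ\det)\,\pi^\sigma\nu^{-1/2},\qquad\text{so that}\quad T^2\pi=\pi\nu^{-1}.$$

A *standard module* is a normalized induced representation $\delta_1\times\dots\times\delta_\ell$ with $\delta_i\in\mathcal D$ and $e(\delta_1)\ge\dots\ge e(\delta_\ell)$. Its unique irreducible quotient $\pi$ has as *parameter* the multiset $\{\delta_i\}$. Let $c_\pi(\delta)$ be the multiplicity of $\delta$ in it. The Speh representation $\langle\delta;d\rangle$ has parameter $\{\delta,\delta\nu^{-1},\dots,\delta\nu^{1-d}\}$. It is omitted from products when $d=0$.

For $E=\mathbb C$, write $\mu(z)=(z/|z|)^\kappa$ with $\kappa$ odd. Define $w(\delta)\in\frac12+\mathbb Z$ by $\delta(z)=z^{\kappa/2+w(\delta)}$ for $|z|=1$. The Weil representation of one skew-Hermitian line contains exactly the characters with $w>0$, each once. That of the other line contains exactly those with $w<0$. Call these lines *positive* and *negative*.

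Call $\delta$ a *vacuum character* if $E=\mathbb C$ and $w(\delta)=\pm\frac12$. Note that $w(T\delta)=-w(\delta)$. For $p$-adic $F$, every $\delta$ is non-vacuum.

**Throughout, $F=\mathbb R$ or $F$ is $p$-adic with $p$ odd.** This assumption is used only through the following statement.

**(DS)** Every $\delta\in\mathcal D$ has $m(\delta)=1$, and the corresponding space $V(\delta)$ satisfies (1).

For $F=\mathbb R$ this is the rank one case [GGP, §3.1]. For $p$ odd it follows from Le's theorem, since twisting by $\nu^s$ changes neither $m_V$ nor (1). For $p=2$, our results hold conditionally on (DS).

**Theorem A.** *Every standard module $I=\delta_1\times\dots\times\delta_\ell$ has $m(I)=1$. The space with $m_V(I)=1$ is $V=\bigoplus_iV(\delta_i)$. Conjecture 1 holds.*

Over $\mathbb R$, the signature of this space is $(\#\{i:w(\delta_i)>0\},\ \#\{i:w(\delta_i)<0\})$.

Define a *block* to be a representation of one of the following forms, with $d\ge1$:
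$$\langle\delta;d\rangle\times\langle T\delta;d-1\rangle,\qquad \langle T\delta;d\rangle\times\langle\delta;d\rangle,\qquad \langle\delta;d\rangle\ \text{ with $\delta$ a vacuum character}.$$

**Theorem B.** *For an irreducible unitary representation $\pi$, the following are equivalent.*

- (a) *$m(\pi)\neq0$, or equivalently $m(\pi)=1$.*
- (b) *$c_\pi(\delta)\le c_\pi(T\delta)$ for every non-vacuum $\delta\in\mathcal D$ with $e(\delta)\ge\frac12$.*
- (c) *The Speh factors of $\pi$ (see §2) can be grouped into blocks.*

**Corollary C.** *Conjecture 2 holds over $p$-adic fields with $p$ odd. Over $\mathbb R$ the same criterion holds after allowing, besides (2), arbitrary summands $\delta\boxtimes\mathrm{Sym}^d$ with $\delta$ a unitary vacuum character.*

### Method

We adapt the strategy that Pattanayak, Wu and Zhang [PWZ] used for $\mathrm{GL}_n(\mathbb R)\subset\mathrm{GL}_n(\mathbb C)$. Central weights kill the homology of unwanted orbits, which gives multiplicity one on a reducible induced module. Uniqueness and continuity then force the period to descend to its unitary quotient.

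Schwartz homology is due to Chen and Sun [CS], and Xue [Xu] applied it to the untwisted conjectures. Reductions by extreme exponents go back to Mœglin–Waldspurger [MW] and, in the non-tempered setting, to Chan [Ch]. Our $p$-adic orbit computation extends the one in [GGP].

For necessity, [PWZ] uses derivatives, which are not available for $\mathrm U(V)$. We instead cover $\pi$ by a module induced from $\mathcal D$ and from copies of one representation $\langle\delta;2\rangle$.

## 2. Preliminaries

**Speh representations.** The *centre* of $\langle\delta;d\rangle$ is $e(\delta)-(d-1)/2$. By Tadić [Ta] and Vogan [Vo], the irreducible unitary representations are exactly the products of Speh representations $u$ of centre $0$ and of pairs $u\nu^s\times u\nu^{-s}$ with $0<s<\frac12$. We call the individual terms $u$ and $u\nu^{\pm s}$ the *Speh factors*. We use two standard facts.

**(S1)** A product of Speh representations whose centres differ pairwise by less than $1$ is irreducible. It is therefore independent of the order of the factors, and its parameter is the union of theirs.

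Indeed, after a twist the centres lie in $(-\frac12,\frac12)$. The product with its Hermitian dual is then irreducible by the classification.

**(S2)** The representation $\langle\delta;d\rangle$ is a quotient of $\delta\times\langle\delta\nu^{-1};d-1\rangle$ and of $\langle\delta;d-1\rangle\times\delta\nu^{1-d}$. Dually, it embeds in $\langle\delta\nu^{-1};d-1\rangle\times\delta$.

**Weil representations.** The restriction of $\omega_{V'\oplus V''}$ to $\mathrm U(V')\times\mathrm U(V'')$ is $\omega_{V'}\otimes\omega_{V''}$.

Suppose $V=X\oplus V_0\oplus X'$, with $X,X'$ isotropic and in duality. The mixed model (see [GI, §7]) realizes $\omega_V^\vee$ on $\mathcal S(X',\omega_{V_0}^\vee)$, as follows.

- $\mathrm{GL}(X)$ acts geometrically, twisted by $\mu^{-1}\nu^{1/2}$, and $\mathrm U(V_0)$ acts on the values.
- The unipotent radical of the stabilizer of $X$ acts pointwise in $x\in X'$, and trivially at $x=0$.
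- The centre of this radical is the space of Hermitian forms $b$ on $X'$. It acts by multiplication by $\psi(b(x,x))$.

If $E=\mathbb C$ and $V$ is positive definite, the Fock model shows that the constituents of $\omega_V$ are $\mathrm{Sym}^jV\otimes\det^{(\kappa+1)/2}$ for $j\ge0$. In the negative definite case they are $\mathrm{Sym}^jV^*\otimes\det^{(\kappa-1)/2}$. So for definite $V$ of dimension at least $2$, the only character in $\omega_V$ is the vacuum character of that sign composed with $\det$.

**Homology.** Fix $V$, put $H=\mathrm U(V)$, and write
$$h_*(\pi)=H_*(H,\pi\otimes\omega_V^\vee).$$
This is smooth homology for $p$-adic $F$. For $F=\mathbb R$ it is Schwartz homology, and tensor products are completed.

The isotypic components of $\omega_V$ for the compact centre of $H$ are irreducible or zero. Hence $\operatorname{Hom}_H(\pi,\omega_V)$ is the (continuous) dual of $h_0(\pi)$. A finite-dimensional $h_0(\pi)$ is Hausdorff, by the open mapping theorem.

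We use long exact sequences and Shapiro's lemma, proved over $\mathbb R$ in [CS, §7]. By [CS, Theorem 7.7], the Schwartz homology of a module $A$ for an almost linear Nash group $S$ is computed by the complex $(\wedge^*(\mathfrak s/\mathfrak k_S)\otimes A)_{K_S}$, where $K_S$ is maximal compact. This has two consequences.

**(H1)** If a $K_S$-fixed element of $\mathfrak s$ acts invertibly on this complex, then all homology vanishes. Indeed, its action is null-homotopic by Cartan's formula.

**(H2)** Vanishing of all homology passes to countable inverse limits with surjective transition maps, by the Mittag-Leffler argument.

## 3. The contribution of an orbit

Let $\pi=\pi_1\times\dots\times\pi_\ell$ be induced from $\tau=\bigotimes\pi_i$ on $P=MN$. Assume the $\pi_i$ are irreducible, and are characters if $E=\mathbb C$. Then $\pi$ is a space of sections over the variety of flags $W_1\subset\dots\subset W_\ell=V$.

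Each flag admits a decomposition
$$V=\bigoplus_{i,j}V_{ij},\qquad W_c=\bigoplus_{i\le c}\bigoplus_jV_{ij},$$
in which $V_{ij}$ pairs perfectly with $V_{ji}$ and is orthogonal to every other summand. To see this, refine the flag and make the Gram matrix monomial by a triangular change of basis.

The $H$-orbit $O$ of the flag is determined by the dimensions $d_{ij}=\dim V_{ij}$ and the isometry classes of the $V_{ii}$. It is open exactly when $V_{ij}=0$ for all $i\ne j$. The finitely many orbits give a filtration of $\pi|_H$ with subquotients $\pi_O$.

Let $\theta$ be the involution of $\mathrm{GL}(V)$ with fixed group $H$. The stabilizer $S=H\cap P$ has Levi factor
$$L=\prod_i\mathrm U(V_{ii})\times\prod_{i<j}\mathrm{GL}(V_{ij}),$$
and
$$\mathfrak s\otimes_FE=\mathfrak p\cap\theta\mathfrak p=\bigoplus_{i\le k,\ j\ge l}\operatorname{Hom}(V_{kl},V_{ij}).\tag{3}$$
The image of $S$ in $M$ lies in the parabolic subgroup $Q=M\cap\theta P$ and contains its unipotent radical. In the $i$-th factor of $M$, the group $Q$ is block upper triangular for the order $V_{i\ell},\dots,V_{i1}$.

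The modulus characters satisfy
$$\Delta_P^{1/2}\Delta_S^{-1}=\Delta_Q^{-1/2}\quad\text{on }L.\tag{4}$$
To check this, compare the decompositions of $\mathfrak n$ and of $\mathfrak p\cap\theta\mathfrak p$. The summands $\mathfrak n\cap\theta\mathfrak n$ and $\mathfrak n\cap\theta\mathfrak m$ cancel. The summand $\mathfrak m\cap\theta\mathfrak m$ has trivial modulus. So does $\mathfrak n\cap\theta\mathfrak n^-$, since $\theta$ carries it to its dual. Only $\mathfrak m\cap\theta\mathfrak n$ remains.

Let $r_Q\tau$ be the normalized Jacquet module. For $E=\mathbb C$ this means the character $\tau\Delta_Q^{-1/2}$. We write its irreducible subquotients as $\bigotimes\pi_{ij}$. Let $Z\subset L$ be the centre of $\prod_{i<j}\mathrm{GL}(V_{ij})$. Let $\xi$ be the character equal to $\mu^{-1}\nu^{1/2}$ on each of these factors.

**Resonance for $p$-adic $F$.** Call $O$ *resonant* if $Z$ acts trivially on some $(\bigotimes\pi_{ij})\otimes\xi$. This implies
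$$e(\pi_{ij})=e(\pi_{ji})-\tfrac12\qquad(i<j,\ V_{ij}\ne0).\tag{5}$$

**Resonance for $F=\mathbb R$.** Write $\pi_{ij}=\chi_{ij}\circ\det$. For $i<j$, define $x_{ij}$ and $y_{ij}$ by
$$(T\chi_{ji}/\chi_{ij})(z)^{d_{ij}}=z^{x_{ij}}\bar z^{\,y_{ij}},$$
and put both equal to $0$ if $V_{ij}=0$. The corresponding factor of $Z$ acts on $r_Q\tau\otimes\xi$ by the inverse of this character. We have
$$\operatorname{Re}(x_{ij}+y_{ij})=d_{ij}\bigl(2e(\chi_{ji})-2e(\chi_{ij})-1\bigr),\qquad x_{ij}-y_{ij}=-d_{ij}\bigl(w(\chi_{ij})+w(\chi_{ji})\bigr).\tag{6}$$
An *upper set* is a set $U$ of pairs $i<j$ such that $(i,j)\in U$, $a\le i$ and $b\ge j$ imply $(a,b)\in U$. Call $O$ *resonant* if all $x_{ij},y_{ij}$ are integers and
$$\sum_Ux_{ij}\ge0,\qquad\sum_Uy_{ij}\ge0\qquad\text{for every upper set }U.\tag{7}$$

Over either field, call $\bigotimes\pi_{ij}$ *matched* if $\pi_{ij}\cong T\pi_{ji}$ for all $i<j$ and $m_{V_{ii}}(\pi_{ii})\neq0$ for all $i$. Zero spaces impose no condition.

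**Lemma 1.**

1. *If $O$ is not resonant, then $h_*(\pi_O)=0$.*
2. *If $r_Q\tau$ has a matched irreducible quotient, then $h_0(\pi_O)\ne0$.*
3. *If $F$ is $p$-adic and $h_0(\pi_O)\ne0$, then $r_Q\tau$ has a matched irreducible subquotient.*
4. *Let $F=\mathbb R$, and suppose $\pi_O\otimes\omega_V^\vee$ has a nonzero continuous invariant functional. If both sums in (7) vanish for $U=\{(a,b):a\le c\}$, then $m_{V_{ii}}(\pi_{ii})\ne0$ for every $i\le c$.*

*Proof.* By (3), $S$ stabilizes the isotropic space $X=\bigoplus_{i<j}V_{ij}$. Use the mixed model with $X'=\bigoplus_{i<j}V_{ji}$ and $V_0=\bigoplus_i V_{ii}$. The unipotent radical of $S$ acts trivially on $X^\perp/X$. By (4), evaluation at $0$ therefore gives a surjection of $S$-modules
$$\tau\Delta_P^{1/2}\Delta_S^{-1}\otimes\omega_V^\vee\longrightarrow\mathcal M:=r_Q\tau\otimes\xi\otimes\omega_{V_0}^\vee.\tag{8}$$
The group $\mathrm{GL}(V_{ij})$ acts on $\pi_{ji}$ through the conjugate inverse transpose. So an irreducible $\bigotimes\pi_{ij}$, tensored with $\xi\otimes\omega_{V_0}^\vee$, has a nonzero $L$-invariant functional exactly when it is matched. Restriction of sections to $O$ and Shapiro's lemma now give assertion 2.

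*The $p$-adic case.* The group $H\cap N$ acts trivially on $\tau$. It contains all Hermitian forms on each $V_{ji}$ with $i<j$. Taking coinvariants under these forms replaces $\omega_V^\vee$ by its fibre at $0$. Thus (8) is the map to the coinvariants of the unipotent radical of $S$. It follows that
$$h_*(\pi_O)=H_*(L,\mathcal M).$$
This gives assertion 3. It also gives assertion 1, because $Z$ acts trivially on homology.

*The real case.* By Borel's lemma [CS, §8], $\pi_O$ has a complete filtration whose graded pieces are spaces of Schwartz sections on $O$, twisted by $\mathrm{Sym}^k\mathcal N$. Here $\mathcal N$ is the complexified conormal space. The real trace form identifies it with $\mathfrak n\cap\theta\mathfrak n$. By Shapiro's lemma we must study the $S$-modules
$$A_k\otimes\omega_V^\vee,\qquad A_k=\tau\Delta_P^{1/2}\Delta_S^{-1}\otimes\mathrm{Sym}^k\mathcal N.$$

First consider the submodule $A_k\otimes\mathcal S(X'\smallsetminus0,\omega_{V_0}^\vee)$. Choose $K_S\subset L$, and let $b\in\mathfrak s$ be a sum of $K_S$-invariant positive definite forms on the spaces $V_{ji}$, $i<j$. On the homology complex, $b$ acts as a nonzero multiple of the function $b(x,x)$ plus a commuting nilpotent operator. This operator is invertible on Schwartz functions on $X'\smallsetminus0$. So the submodule has no homology, by (H1).

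The quotient is filtered completely by the order of vanishing at $0$. Its graded pieces, as $L$-modules, are
$$\mathcal M\otimes\mathrm{Sym}^k\mathcal N\otimes\mathrm{Sym}^{k'}(X\oplus\bar X).\tag{9}$$

For an upper set $U$, let $t_U(z)\in Z$ act by $z$ on $V_{ij}$ and by $\bar z^{-1}$ on $V_{ji}$ for $(i,j)\in U$, and trivially elsewhere. On $X\oplus\bar X$ and on every summand of (3), it acts through the characters $1,z,\bar z,z\bar z$. Indeed, for a summand of (3), $(k,l)\in U$ forces $(i,j)\in U$, and $(j,i)\in U$ forces $(l,k)\in U$.

Hence, if the trivial character of $Z$ occurs in the homology complex of (9), then $O$ is resonant. Otherwise $Z$ acts on that complex through finitely many nontrivial characters, and a generic element of $\operatorname{Lie}Z$ acts invertibly. Assertion 1 follows from (H1) and (H2).

For assertion 4, a continuous functional on an inverse limit factors through a finite stage. So some module (9) has a nonzero $L$-invariant functional. By hypothesis, $t_U$ acts trivially on $\mathcal M$. The functional is therefore nonzero on the tensor product of $\mathcal M$ with the symmetric algebra of the $t_U$-fixed part of $\mathcal N\oplus X\oplus\bar X$.

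Let $i\le c$. The group $\mathrm U(V_{ii})$ acts nontrivially only on the summands $\operatorname{Hom}(V_{ii},V_{ab})$ and $\operatorname{Hom}(V_{ba},V_{ii})$ with $a<i<b$. These have $t_U$-weights $z$ and $\bar z$. So $\mathrm U(V_{ii})$ acts trivially on the fixed part, and $\pi_{ii}\otimes\omega_{V_{ii}}^\vee$ has a nonzero invariant functional. ∎

For $p$-adic $F$ we need bounds on exponents. Fix $i$ and a cut $c$. Call $(\pi_{ij})_{j>c}$ an *initial part* of $\pi_i$, and $(\pi_{ij})_{j\le c}$ a *final part*. The *mean* of a nonempty part is the average of its exponents $e(\pi_{ij})$, weighted by $d_{ij}$. Casselman's criterion gives (E1) below. The geometric lemma for $\delta\times\delta\nu^{-1}$ then gives (E2).

**(E1)** If $\pi_i=\delta\in\mathcal D$, initial parts have mean $\ge e(\delta)$ and final parts have mean $\le e(\delta)$. Equality holds only when the part exhausts $\pi_i$.

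**(E2)** If $\pi_i=\langle\delta;2\rangle$, final parts have mean $\le e(\delta)$. Initial parts have mean $\ge e(\delta)-1$, with equality only if their cuspidal support is that of $\delta\nu^{-1}$.

**Lemma 2.** *Suppose each $\pi_i$ is $\delta_i$ or $\langle\delta_i;2\rangle$, with $\delta_i\in\mathcal D$. Suppose that for $i\le r$ we have $\pi_i=\delta_i$ and $e(\delta_i)\ge e(\delta_j)$ for all $j>i$. Then every resonant orbit has $V_{ij}=0$ for $i\le r$ and $j\ne i$.*

*Proof.* Otherwise, take the least $i\le r$ with $V_{ij}\ne0$ for some $j>i$.

If $F=\mathbb R$, then $(i,j)$ is the only pair in the upper set $\{(a,b):a\le i\}$ whose space is nonzero. By (6), $x_{ij}+y_{ij}\le-1$. This contradicts (7).

If $F$ is $p$-adic, then $(\pi_{ij})_{j>i}$ has mean $\ge e(\delta_i)$. By minimality of $i$, each corresponding $\pi_{ji}$ is a final part of $\pi_j$. So $e(\pi_{ji})\le e(\delta_j)\le e(\delta_i)$. This contradicts (5). ∎

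## 4. Standard modules

### Proof of Theorem A

By Lemma 2, no non-open orbit is resonant for $I$. By Lemma 1, $h_*(I)$ is the sum of the contributions of the open orbits.

As $V$ varies, the open orbits correspond to tuples of isometry classes $(V_{11},\dots,V_{\ell\ell})$. In degree zero such an orbit contributes
$$\bigotimes_iH_0\bigl(\mathrm U(V_{ii}),\delta_i\otimes\omega_{V_{ii}}^\vee\bigr).$$
By (DS), this is one-dimensional if $V_{ii}=V(\delta_i)$ for all $i$, and zero otherwise. This proves the assertions about $I$.

Every irreducible representation is a quotient of a standard module, and a generic one equals its standard module. So it remains to check (1).

Let $M_i$ be the Langlands parameter of $\delta_i$, of dimension $n_i$. The parameters $M_i\otimes{}^\sigma M_j^\vee\otimes\mu^{-1}$ and $M_j\otimes{}^\sigma M_i^\vee\otimes\mu^{-1}$ are conjugate duals. Since $\psi_E$ is $\sigma$-invariant, the product of their root numbers is
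$$\det(M_i\otimes{}^\sigma M_j^\vee\otimes\mu^{-1})(-1)=\omega_{\delta_i}(-1)^{n_j}\,\omega_{\delta_j}(-1)^{n_i}\,\omega_{E/F}(-1)^{n_in_j}.$$
Multiplying over $i<j$ shows that the right side of (1) is the product of the corresponding expressions for the $\delta_i$. The left side is multiplicative too, so (DS) gives (1). ∎

### Continuity of the period

Fix a standard module and let $V$ be its space from Theorem A. For $s\in(i\mathbb R)^\ell$, put
$$I(s)=\delta_1\nu^{s_1}\times\dots\times\delta_\ell\nu^{s_\ell}.$$
All these modules have the same $V$. Realize them on one vector space by restriction to the standard maximal compact subgroup $K$.

**Proposition 3.** *There are nonzero $H$-invariant functionals $J_s$ on $I(s)\otimes\omega_V^\vee$ such that $J_s(f\otimes\phi)$ is continuous in $s$ for all $f$ and $\phi$.*

*Proof for $p$-adic $F$.* Let $R$ be the ring of continuous functions on $(i\mathbb R)^\ell$. Regard the family $I(s)$ as one smooth representation $I_R$ over $R$, and repeat the proof of Theorem A.

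For a non-open orbit, the proof of Lemma 2 shows that each subquotient $\bigotimes\pi_{ij}$ violates (5). So some $z\in Z$ acts on the corresponding piece of $\mathcal M$ by a function of constant absolute value different from $1$. Then $z-1$ acts by a unit of $R$, and the piece has no homology.

On the stabilizers of the open orbits the twisting characters are trivial. Hence $h_0(I_R)\cong R$. Specializing the surjection $I_R\otimes\omega_V^\vee\to R$ at $s$ gives $J_s$.

*Proof for $F=\mathbb R$.* We may assume $n\ge2$. Choose an orthogonal basis whose $i$-th line is $V(\delta_i)$. Then $H=\{h:h\Sigma h^*=\Sigma\}$ for a diagonal sign matrix $\Sigma$. The upper triangular Borel subgroup $B$ meets $H$ in $\mathrm U(1)^n$. Choose a nonzero $\phi_0\in\omega_V$ of weight $\bigotimes\delta_i$ under this torus, and put
$$J_s(f\otimes\phi)=\int_Hf_s(h)\,\langle\omega_V^\vee(h)\phi,\phi_0\rangle\,dh.\tag{10}$$
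We show that the integrand has an integrable majorant independent of $s$.

Let $r_i(h)$ be the exterior product of the last $i$ rows of $h$, and put $\Xi(h)=\prod_{i<n}\|r_i(h)\|^{-2}$. For $h\in H$, the vector $r_i(h)$ has square length $\pm1$ for the form $\wedge^i\Sigma$. So $\|r_i(h)\|\ge1$. Since the $e(\delta_i)$ decrease, the Iwasawa decomposition gives
$$|f_s(h)|\le\sup_K|f|\cdot\prod_{i<n}\|r_i(h)\|^{-2(1+e(\delta_{n-i})-e(\delta_{n-i+1}))}\le\sup_K|f|\cdot\Xi(h).$$

Next use the Cartan decomposition of $H$ and the mixed model for a maximal isotropic subspace. A split torus element with entries $a_i\ge1$ has matrix coefficients $O(\prod a_i^{-1})$, by the $L^1$–$L^\infty$ bound. So the coefficient in (10) is at most $C(\phi)\|h\|^{-1}$, where $C$ is a continuous seminorm. Also $\|h\|^{-1}\le\Xi(h)^\varepsilon$ with $\varepsilon=1/(n(n-1))$. It therefore suffices to prove that $\int_H\Xi^{1+\varepsilon}<\infty$.

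Let $D(g)$ be the absolute value of the product of the lower right principal minors of $g\Sigma g^*$ of sizes $1,\dots,n-1$. If $h=bk\in H$ with $b\in B$ and $k\in K$, then $D(k)=\Xi(h)$ and $\Delta_B(b)=\Xi(h)^2$. Integration over the open orbit in $B\backslash\mathrm{GL}_n(\mathbb C)$ gives
$$\int_H\Xi(h)^{1+\varepsilon}\,dh=\text{const}\cdot\int_{K\cap BH}D(k)^{\varepsilon-1}\,dk.$$

For a Hermitian matrix, let $\lambda^{(i)}_j$ be the eigenvalues of its corner of size $i$. By Baryshnikov's theorem [Ba], Lebesgue measure pushes forward to a constant multiple of
$$\prod_{j<k}\bigl|\lambda^{(n)}_j-\lambda^{(n)}_k\bigr|\ \prod_{i,j}d\lambda^{(i)}_j$$
on the cone of interlacing arrays. So $\prod_{i<n}\prod_j|\lambda^{(i)}_j|^{\varepsilon-1}$ is locally integrable on the space of Hermitian matrices.

The map $g\mapsto g\Sigma g^*$ is a submersion. Hence $D^{\varepsilon-1}$ is locally integrable on $\mathrm{GL}_n(\mathbb C)$. Since $D$ transforms on the left under $B$ by a positive character, Fubini's theorem shows that $D^{\varepsilon-1}$ is integrable on $K$.

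Thus (10) defines a continuous invariant functional, and it is continuous in $s$ by dominated convergence. It is nonzero on suitable $f$ supported near the base point of the open orbit. ∎

## 5. Theorem B: (a) implies (b)

**Lemma 4.** *If $\delta$ is non-vacuum, then $m(\langle\delta;2\rangle)=0$.*

*Proof.* Let $F=\mathbb R$. Theorem A for $\delta\times\delta\nu^{-1}$ shows that only a definite plane can contribute. The Fock model then excludes the character $\langle\delta;2\rangle$.

Let $F$ be $p$-adic. Let $\rho$ lie in the cuspidal support of $\delta$. Let $\mathcal C$ be the category of finite length representations of $\mathrm{GL}(V)$ with cuspidal support in $\rho\nu^{\mathbb Z}$.

For a product of cuspidal representations in $\mathcal C$, equation (5) excludes every non-open orbit. The open orbits have no higher homology. Indeed, the restriction of a cuspidal representation to $G^1=\ker\nu$ is a summand of a finite sum of copies of $C_c^\infty(G^1)$, and the unitary group is closed in $G^1$. So $h_i$ vanishes on such products for $i>0$.

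Every irreducible object of $\mathcal C$ embeds in such a product. Hence, for $i\ge1$, vanishing of $h_{i+1}$ on $\mathcal C$ implies vanishing of $h_i$ on $\mathcal C$. The homological dimension is finite, so descending induction shows that $h_0$ is exact on $\mathcal C$.

The standard module $\delta\times\delta\nu^{-1}$ has two constituents: $\langle\delta;2\rangle$ and a generic representation [Ze]. By Theorem A, $m(\langle\delta;2\rangle)=1-1=0$. ∎

Now let $\pi$ be irreducible and unitary. Fix a non-vacuum $\delta$ with $e:=e(\delta)\ge\frac12$. Put $k=c_\pi(\delta)$ and $\eta=\langle\delta;2\rangle$.

**Lemma 5.** *The representation $\pi$ is a quotient of a module*
$$\Pi=\alpha_1\times\dots\times\alpha_r\times\eta^{\times k}\times\beta_1\times\dots\times\beta_t,$$
*where $\alpha_i,\beta_j\in\mathcal D$ and $e(\alpha_1)\ge\dots\ge e(\alpha_r)\ge e>e(\beta_j)$. The parameters of the factors together form the parameter of $\pi$.*

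*Proof.* Consider a product $\langle\alpha;d\rangle\times\pi'$ of Speh representations with centres in $(-\frac12,\frac12)$, and suppose $e(\alpha)\ge\frac12$. Then $d\ge2$. We claim that this product is a quotient of
$$\alpha\times\bigl(\langle\alpha\nu^{-1};d-2\rangle\times\pi'\bigr)\times\alpha\nu^{1-d}.$$

If the centre of $\langle\alpha;d\rangle$ is nonnegative, split off $\alpha$ on the left using (S2). The remaining factor has centre in $[-\frac12,0)$, so it commutes with $\pi'$ by (S1). Then split off $\alpha\nu^{1-d}$ on the right. If the centre is negative, perform these two operations in the opposite order. This proves the claim. The new Speh factor has the same centre as the old one, and $e(\alpha\nu^{1-d})<\frac12$.

Apply the claim repeatedly to the middle product. At each step choose a factor with $\alpha\ne\delta$ and $e(\alpha)\ge e$, taking $e(\alpha)$ as large as possible. At the end, exactly $k$ factors have the form $\langle\delta;d\rangle$, and the parameters of the other factors have all exponents less than $e$. Move those other factors to the right and replace them by their standard modules.

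The lengths $d$ of the $k$ remaining factors are at least $2$. They differ by at most $1$, because of the bound on their centres. If one length exceeds $2$, move a longest factor to the end of this group and split off its last term on the right. The lengths still differ by at most $1$, so (S1) continues to apply. Repeat until all lengths equal $2$. ∎

Assume $m(\pi)\neq0$. Then $m(\Pi)\ne0$. So for some $V$ and some orbit $O$, the module $\Pi_O\otimes\omega_V^\vee$ has a nonzero (continuous) invariant functional. By Lemma 1, $O$ is resonant.

Say that distinct factors $i$ and $j$ are *joined* if $V_{ij}\ne0$. By Lemma 2, no $\alpha$ is joined to another factor. Put $c=r+k$. We prove three statements.

- (i) At most $c_\pi(T\delta)$ copies of $\eta$ are joined to a $\beta$.
- (ii) No two copies of $\eta$ are joined.
- (iii) Every copy of $\eta$ is joined to some factor.

Together they give $k\le c_\pi(T\delta)$, which is (b).

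**The $p$-adic case.** Choose a matched subquotient, by Lemma 1(3). If a $\beta$ is joined to a copy of $\eta$, comparison of cuspidal supports gives $e(\beta)\in e+\frac12\mathbb Z$. Hence $e(\beta)\le e-\frac12$.

Put $d=\sum_{i\le c<j}d_{ij}$. By (E1) and (E2),
$$\sum_{i\le c<j}d_{ij}\,e(\pi_{ij})\ge(e-1)d,\qquad\sum_{i\le c<j}d_{ij}\,e(\pi_{ji})\le(e-\tfrac12)d.$$
By (5), both inequalities are equalities. So each $\beta$ joined to a copy of $\eta$ has exponent $e-\frac12$, and is exhausted by its parts matched with copies of $\eta$. Each copy of $\eta$ joined to a $\beta$ contributes exactly the cuspidal support of $\delta\nu^{-1}$.

Suppose there are $k'$ such copies of $\eta$. Then $(\delta\nu^{-1})^{\times k'}$ has the same cuspidal support as the product of the corresponding $T\beta$. Both are twists of tempered representations by $\nu^{e-1}$. A tempered representation of a general linear group is determined by its cuspidal support. So there are exactly $k'$ such $\beta$, all equal to $T\delta$. This proves (i).

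The cuspidal exponents of $\eta$ lie in one class modulo $\mathbb Z$, and $T$ shifts them by $\frac12$. This proves (ii).

An unjoined copy of $\eta$ would give $\pi_{ii}=\eta$ in a matched subquotient, contrary to Lemma 4. This proves (iii).

**The real case.** Let $i\le c<j$ with $V_{ij}\ne0$. Then $d_{ij}=1$, the character $\chi_{ji}$ is one of the $\beta$, and $\chi_{ij}\in\{\delta,\delta\nu^{-1}\}$. By (6), the integer $x_{ij}+y_{ij}$ is less than $1$, hence at most $0$.

Apply (7) to $U_1=\{(i,j):i\le c<j\}$. It follows that $x_{ij}+y_{ij}=0$ throughout $U_1$. So both sums in (7) vanish on every upper set contained in $U_1$. For $(i,j)\in U_1$, compare the upper set $\{(a,b):a\le i,\ b\ge j\}$ with the upper set obtained by deleting $(i,j)$. This gives $x_{ij}=y_{ij}=0$.

Thus $\chi_{ij}=T\chi_{ji}$ for each joined pair in $U_1$. Since $e(\chi_{ji})<e$, we must have $\chi_{ij}=\delta\nu^{-1}$ and $\chi_{ji}=T\delta$. Each $\beta$ is joined to at most one factor, so (i) follows.

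Next let $r<i<j\le c$ with $V_{ij}\ne0$. Both $\chi_{ij}$ and $\chi_{ji}$ belong to $\{\delta,\delta\nu^{-1/2},\delta\nu^{-1}\}$. By (6),
$$2x_{ij}\le d_{ij}(1-2w(\delta)),\qquad2y_{ij}\le d_{ij}(1+2w(\delta)).$$
Since $|w(\delta)|\ge\frac32$, either all these $x_{ij}$ are negative or all these $y_{ij}$ are negative. The pairs in $U_1$ contribute zero. So the existence of such a pair contradicts (7) for $U_2=\{(i,j):i\le c\}$. This proves (ii).

Both sums in (7) now vanish for $U_2$. By Lemma 1(4), an unjoined copy of $\eta$ would satisfy $m(\eta)\ne0$. Lemma 4 gives (iii). ∎

## 6. Theorem B: (b) implies (c)

Call $\gamma\in\mathcal D$ a *gap* of a Speh factor if both $T^{-1}\gamma$ and $T\gamma$ belong to its parameter. Let $g(\gamma)$ be the number of Speh factors of $\pi$ with gap $\gamma$. We claim that
$$g(\gamma)\le c_\pi(\gamma)\qquad\text{for all non-vacuum }\gamma.\tag{11}$$
If $e(\gamma)\ge0$, then (b) gives $g(\gamma)\le c_\pi(T^{-1}\gamma)\le c_\pi(\gamma)$. The case $e(\gamma)\le0$ follows by symmetry, since the parameter of a unitary representation is invariant under $\gamma\mapsto\gamma\nu^{-2e(\gamma)}$.

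Vacuum factors are already blocks. So fix a non-vacuum $T$-orbit in $\mathcal D$, and identify it with $\mathbb Z$ so that $T$ adds $1$. The Speh factors in this orbit become progressions
$$[u,v]=\{u,u+2,\dots,v\}.$$
Their centres lie in $(-\frac12,\frac12)$, so their midpoints take at most two consecutive integer values. The blocks are the singletons, the pairs $[u,v],[u+1,v-1]$, and the pairs $[u,v],[u+1,v+1]$.

We show by induction on the number of progressions that any such family satisfying (11) splits into blocks. Take a longest progression $[u,v]$. If $u=v$, all progressions are singletons and we are done.

Otherwise, after reflecting $\mathbb Z$ if necessary, all midpoints equal $(u+v)/2$ or $(u+v)/2+1$. Every progression then lies between $u$ and $v+1$. By (11), the gap $u+1$ belongs to another progression. That progression must be $[u+1,v+1]$ or $[u+1,v-1]$. Choose the first if it occurs, and the second otherwise. Remove it together with $[u,v]$.

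The two removed progressions form a block, and their union is an interval of integers. Both sides of (11) drop by one at its interior points. So it suffices to check that its endpoints are not gaps of any progression.

This is clear for $u$ and $v+1$. In the second case, a progression with gap $v$ would end at $v+1$. Its midpoint and length would force it to be $[u+1,v+1]$, which does not occur. Thus (11) persists, and the induction is complete. ∎

## 7. Theorem B: (c) implies (a)

Write $\pi=B_1\times\dots\times B_q$ as a product of blocks. For each block we choose a space $V_t$ and a flag in it, in the notation of §3.

- **The block $\langle\delta;d\rangle\times\langle T\delta;d-1\rangle$.** Take $V_t=V_{12}\oplus V_{11}\oplus V_{21}$ with $V_{11}=V(\delta)$. By (S2) and Frobenius reciprocity, $r_Q\tau$ has a quotient with
$$\pi_{12}=\langle\delta\nu^{-1};d-1\rangle,\qquad\pi_{11}=\delta,\qquad\pi_{21}=\langle T\delta;d-1\rangle.$$
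- **The block $\langle T\delta;d\rangle\times\langle\delta;d\rangle$.** Take $V_t=V_{12}\oplus V_{21}$. Then $\pi_{12}=\langle T\delta;d\rangle$ and $\pi_{21}=\langle\delta;d\rangle$.
- **A vacuum block $\langle\delta;d\rangle$.** Take $V_t=V_{11}$ definite, with the sign of $w(\delta)$.

In each case the quotient is matched. Put $V=\bigoplus_t V_t$, and let $O_0$ be the orbit of the concatenated flag.

For $s\in(i\mathbb R)^q$, put
$$\pi(s)=B_1\nu^{s_1}\times\dots\times B_q\nu^{s_q},$$
viewed as induced from its Speh factors. It is irreducible by (S1). Twisting a whole block preserves the matching. So Lemma 1(2) gives $h_0(\pi(s)_{O_0})\ne0$ for every $s$.

**Generic $s$.** Let $\Omega$ be the open set of flags whose subspaces at the block boundaries are nondegenerate. The orbit $O_0$ is closed in $\Omega$. Indeed, by Witt's theorem it is defined there by two conditions:

- the successive orthogonal complements are isometric to the $V_t$, which is an open and closed condition;
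- within each two-factor block, the intermediate subspace contains its orthogonal complement, which is a closed condition.

So the module $\pi(s)_\Omega$ of Schwartz sections over $\Omega$ surjects onto $\pi(s)_{O_0}$. Hence $h_0(\pi(s)_\Omega)\ne0$.

An orbit outside $\Omega$ has some $V_{ij}\ne0$ with $i$ and $j$ in different blocks $t$ and $t'$. The twist multiplies the character of the corresponding factor of $Z$ by $|z|_E^{d_{ij}(s_t-s_{t'})}$. Thus, for $s$ outside a set of measure zero, no orbit outside $\Omega$ is resonant. For these $s$, Lemma 1(1) and the long exact sequence give
$$h_0(\pi(s))\cong h_0(\pi(s)_\Omega)\ne0.$$

Let $I(s)$ be the standard module of $\pi(s)$. These modules form a family as in Proposition 3. For the values of $s$ just considered, Theorem A shows that $V$ is the space attached to $I(s)$, and that the surjection $h_0(I(s))\to h_0(\pi(s))$ is an isomorphism. So $J_s$ factors through $\pi(s)$ for a dense set of $s$.

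**Passing to $s=0$.** Let $\mathcal K(s)$ be the kernel of $I(s)\to\pi(s)$. It is the kernel of the absolutely convergent Langlands intertwining integral.

On each finite-dimensional $K$-isotypic subspace, that operator is continuous in $s$. Its rank there is constant, since $\pi(s)|_K$ does not depend on $s$. Its kernels therefore vary continuously.

By Proposition 3, $J_0(f\otimes\phi)=0$ for every $K$-finite $f\in\mathcal K(0)$. Over $\mathbb R$ this extends to all $f\in\mathcal K(0)$ by density. So the nonzero functional $J_0$ descends to $\pi$, and $m(\pi)=1$. This completes the proof of Theorem B. ∎

**Proof of Corollary C.** A representation of Arthur type is a product of Speh representations of centre $0$. Blocks of the second kind cannot occur, because the centres of their two factors differ by $\frac12$. A block of the first kind is a discrete series when $d=1$, and otherwise has an A-parameter of the form (2) with $N$ irreducible. Blocks of the third kind exist only over $\mathbb R$, where they give the additional summands. Now apply Theorem B. ∎
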